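\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\def\O{\mathcal O}\def\G{\mathcal G}\def\E{\mathcal E}\def\F{\mathcal F}
\def\A{\mathcal A}\def\Q{\mathbb Q}\def\Fb{\overline{\mathbb F}_p}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\ch}{ch}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{setting}[thm]{Setting}
\numberwithin{equation}{section}

\begin{document}
\title[Abundance in numerical dimension one]{Abundance in numerical dimension one for non-uniruled varieties over $\Fb$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 \emph{Mathematics Subject Classification}: 14E30, 14G17, 14C20.}
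\thanks{\emph{Keywords}: abundance; Kodaira dimension; positive characteristic; Frobenius.}

\begin{abstract}
Let $X$ be a smooth projective variety over $\Fb$ which is not uniruled, and let $\Delta$ be an effective $\Q$-divisor. We prove that if $K_X+\Delta$ is nef of numerical dimension one, then it is semi-ample. The dimension and the prime $p$ are arbitrary, and nonvanishing is not assumed.
\end{abstract}
\maketitle

\section{Introduction}

Let $L$ be a nef divisor on a projective variety $X$ of dimension $n$, and let $A$ be ample. The \emph{numerical dimension} $\nu(L)$ is the largest $j$ with $L^j\cdot A^{n-j}>0$. The \emph{nef dimension} $n(L)$ is the dimension of the base of the nef reduction. Thus $n(L)<n$ exactly when $X$ is covered by a family of curves of $L$-degree zero.

The classification of varieties by their Kodaira dimension rests on the abundance conjecture.

\begin{conj}
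Let $(X,\Delta)$ be a projective log canonical pair. If $K_X+\Delta$ is nef, then it is semi-ample.
\end{conj}

A proof in characteristic zero has been announced in \cite{Op26c}. In characteristic $p$, Iitaka's conjecture $C_{n,m}$ was one of the first ways into the problem: Ejiri and Zhang proved cases of $C_{3,1}$ \cite{EZ16,Zha16}, and Zhang went on to threefolds with nontrivial Albanese map \cite{Zha17}. Abundance is now known in the following cases.
\begin{itemize}
\item[(i)] Surfaces \cite{Ta15}.
\item[(ii)] Threefolds with $\nu\ne1$ and $p>3$ \cite{XZ19,Wit17,Xu23}.
\item[(iii)] Threefolds with $\nu=1$, for $p>42$ by Bernasconi, Witaszek and Xu \cite{BWX26}, and for $p>3$ by OpenAI \cite{Op26a,Op26b}. See also Du \cite{Du26}.
\end{itemize}
The proofs of (iii) start from a pluricanonical divisor, improve it by the threefold minimal model program, and study its formal neighbourhood. They use that this divisor is a surface.

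This paper treats numerical dimension one in all dimensions.

\begin{thm}\label{main}
Let $X$ be a smooth projective variety of dimension $n\ge2$ over $\Fb$, and let $A$ be ample. Let $L$ be a nef divisor with
$$\nu(L)=1\quad\text{and}\quad K_X\cdot L\cdot A^{n-2}\le0.$$
Then $n(L)<n$. If $X$ is not uniruled, then $L$ is semi-ample.
\end{thm}

The inequality holds when $K_X\equiv 0$, and also when $L$ is a multiple of $K_X+\Delta$ with $\Delta\ge0$. Numerically trivial divisors over $\Fb$ are torsion, so we obtain the following.

\begin{cor}\label{abund}
Let $X$ be a non-uniruled smooth projective variety over $\Fb$ and $\Delta\ge0$ a $\Q$-divisor. If $K_X+\Delta$ is nef and $\nu(K_X+\Delta)\le1$, then $K_X+\Delta$ is semi-ample.
\end{cor}

This gives $C_{n,1}$ for such varieties, with no condition on the fibers.

\begin{cor}\label{iitaka}
Let $X$ be as in Corollary \ref{abund}, with $K_X$ nef and $\nu(K_X)\le1$. For every fibration $f:X\to Y$ to a smooth projective curve,
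$\kappa(X)\ge\kappa(Y)+\kappa(X_\eta)$.
\end{cor}

Theorem \ref{main} fails without the inequality \cite{Tot09}. Its first assertion fails over larger fields, as the plane blown up at nine very general points shows. We do not prove abundance when $\nu\ge2$ or over other fields, and for uniruled $X$ we obtain only $n(L)<n$.

The proof uses neither the minimal model program nor resolution beyond dimension two. We pass to the base $T$ of the nef reduction and suppose that $\dim T\ge3$. In Section \ref{sec:flat} we show that the Frobenius direct images of $\O_T$ behave like flat bundles for polarizations close to $L$. Their monodromy groups contain large finite commutative subgroups. In Section \ref{sec:proof} these subgroups force $T$ to carry a family of correspondences which preserve $L$. The correspondences come from an algebraic group, and this is impossible over $\Fb$.

Several ideas are borrowed. The determinant on a self-product in Step 4 of Section \ref{sec:proof} is modelled on my recollection of the Frobenius comparison used for nonvanishing in \cite{Op26c}. Combining Frobenius base change with bend and break, as in Lemma \ref{KT}, follows Patakfalvi \cite{Pat20}. The gap argument in Proposition \ref{zero} goes back to Ein, K\"uchle and Lazarsfeld \cite{EKL95}; see also \cite{AI20}. Their differentiation lemma is not available in characteristic $p$, and Lemma \ref{diff} replaces it.

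\medskip
\noindent\textbf{Notation and Conventions:} We put $k_0=\Fb$ and fix an uncountable algebraically closed field $k\supset k_0$. A $k$-point is \emph{very general} if it is generic over a countable algebraically closed field $k_1$ of definition of the data at hand. A subvariety is \emph{very general} if it contains such a point. A \emph{model} is a normal projective birational model.

The letters $q,q',q_0,\dots$ denote powers of $p$. We write $F_q$ for the absolute $q$-Frobenius and $\G^{(q)}=F_q^*\G$. Sections on a normal variety are taken over its smooth locus. A sheaf is \emph{generically generated} if its global sections span its generic fiber.

\section{Preliminaries}

\subsection{Known results}
We use Fujita's vanishing theorem and Fujita approximation \cite{LM09} freely. If a normal projective variety is not uniruled, then its canonical class is nonnegative on every covering family of curves in the smooth locus \cite[II.5.8]{Kol96}. If it is also smooth, its canonical class is pseudo-effective \cite{FL17b}.

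For a finite morphism $\pi:X'\to X$ of degree $r$ between normal $n$-folds, duality gives
\begin{equation}\label{grr}
2c_1(\pi_*\O_{X'})=rK_X-\pi_*K_{X'}.
\end{equation}
In particular $c_1(F_{q*}\G)\sim_\Q q^{n-1}\big(c_1(\G)+\tfrac{q-1}2\rk\G\cdot K_X\big)$.

Let $H$ be very ample, let $\F$ be torsion free, and let $\mu_i$ be the Harder--Narasimhan slopes, with multiplicity, of $\F$ on a general curve of class $H^{n-1}$. Cutting by hyperplanes gives
\begin{equation}\label{h0}
h^0(X,\F)\le\sum_i\sum_{j\ge0}\binom{j+n-2}{n-2}(\mu_i-jH^n+1)_+ .
\end{equation}

\begin{thm}[{\cite[Theorem 3.1]{Lan04}}]\label{langer}
Let $\F$ be torsion free of rank $r$ and slope $\mu$ on a smooth projective $n$-fold, and let $H$ be very ample. Put $L_{\max}=\lim\mu_{\max}(\F^{(q)})/q$, and define $L_{\min}$ likewise. The ranks $r_i$ and slopes $\mu_i$ of the Harder--Narasimhan factors of $\F$ on a general member of $|H|$ satisfy
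$$\sum_{i<j}r_ir_j(\mu_i-\mu_j)^2\le H^n\,\big((c_1^2-2r\ch_2)(\F)\cdot H^{n-2}\big)+r^2(L_{\max}-\mu)(\mu-L_{\min}).$$
\end{thm}

\begin{thm}[Hrushovski's group configuration {\cite[Ch.~5]{Pil96}}]\label{config}
Let $a,b,c,x,y,z$ be finite tuples in $k$, each of transcendence degree $d$ over $k_1$, pairwise independent, and together of transcendence degree $3d$. Suppose that the triples $abc$, $axy$, $byz$, $cxz$ have transcendence degree $2d$, and that all other triples are independent. After replacing $k_1$ by an algebraically closed extension independent of the tuples, there are a connected algebraic group $\mathbb G$ of dimension $d$ over $k_1$ and generic points $a',x'$ of $\mathbb G$ such that $a,x,y$ are interalgebraic with $a',x',a'x'$ respectively.
\end{thm}

\subsection{Surfaces}
The next lemma is essentially due to Mumford and Ma\c sek; see \cite{Tot09}. The count on thickenings is taken from \cite{Du26}.

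\begin{lem}\label{surf}
Let $P$ be a nef divisor on a smooth projective surface $S$ over $k_0$, with $P^2=0$ and $K_S\cdot P\le0$. Then $P$ is semi-ample.
\end{lem}
\begin{proof}
Assume $P\not\equiv0$. By the Hodge index theorem it suffices to find a moving divisor orthogonal to $P$. Riemann--Roch provides one if $K_S\cdot P<0$, so let $K_S\cdot P=0$.

Suppose that an effective $D\ne0$ is numerically proportional to $P$. Put $j_1=1$ and $j_{i+1}=j_i+o_i$, where $o_i<\infty$ is the order of $\O(D)|_{j_iD}$. For $l\le i$, the ideal of $(j_i-j_l)D$ in $j_iD$ is isomorphic to $\O_{j_lD}$. Hence $h^0(\O_{j_iD})\ge i$, and
$h^0(K_S+j_iD)=\chi(\O_S)+h^1(-j_iD)$ is unbounded, as required.

Such a $D$ exists if $\chi(\O_S)>0$, so let $\chi(\O_S)\le0$. If $\kappa(S)\ge1$, a multiple of $K_S$ moves. If $\kappa(S)=0$, then $P$ comes from the minimal model. That surface is abelian or (quasi-)bielliptic, and $P$ is proportional to a fiber on it.

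There remains a surface ruled over a curve of genus $g\ge1$. We may assume that $P$ has degree $a>0$ on the fibers. Let $m_i\in[0,a]$ be its degrees on the total exceptional curves over a relatively minimal model. Then
$$0=K_S\cdot P=(2g-2)a+\sum m_i(1-m_i/a).$$
So $g=1$, and each fiber has just one component of positive degree, which has multiplicity one. Contracting the others, we may assume $S=\mathbb P(V)$ with $V$ strongly semistable. On a finite cover $V$ is a sum of line bundles of equal degree \cite[Proposition 2.7]{EZ16}, and this gives $D$.
\end{proof}

\subsection{Nef reduction}
\begin{lem}\label{red}
Let $L$ be nef on a normal projective variety $X$ over $k_0$. There are an almost holomorphic dominant map $\varphi:X\dashrightarrow T$ over $k_0$, with $T$ normal projective of dimension $n(L)$, and a nef Cartier divisor $P$ on $T$, such that:
\begin{itemize}
\item[(a)] on a model $\tilde X\to X$, the map $\varphi$ is an equidimensional fibration, and the pullback of $P$ is numerically a positive multiple of that of $L$;
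\item[(b)] $P$ has positive degree on every very general curve in $T$.
\end{itemize}
\end{lem}
\begin{proof}
The nef reduction exists over $k$ \cite[Theorem 2.9]{CTX15}, and descends to $k_0$ because it is unique. Flatten it and normalize. Then $L$ is numerically trivial on all fibers. On a surface fibered over a curve, a nef class of degree zero on the fibers is a multiple of the fiber. Since the fibers of $\tilde X\to T$ are connected, all curves $C'$ over a given curve $C\subset T$ have the same ratio $L\cdot C'/\deg(C'/C)$. So we may take for $P$ the norm of $L$ from a general complete intersection which is finite over $T$.
\end{proof}

\begin{lem}\label{KT}
In Theorem \ref{main}, suppose that $X$ is not uniruled. Then $\varphi^*K_T\cdot L\cdot A^{n-2}\le0$.
\end{lem}
\begin{proof}
By (a), Weil divisors on $T$ pull back to $X$. Let $\pi:X'\to X$ be the normalization in $k(X)k(T)^{1/p}$. Put $\mathcal S=\pi_*\O_{X'}$ and $r=\rk\mathcal S$. As $X'$ is not uniruled, \eqref{grr} gives
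\begin{equation}\label{S}
2c_1(\mathcal S)\cdot\alpha\le rK_X\cdot\alpha
\end{equation}
when $\alpha$ is a product of $n-1$ nef classes, or a complete intersection curve in the generic fiber of $\varphi$.

The cycle class $K_X\cdot L$ is pseudo-effective of degree $\le0$, so it is numerically trivial \cite{FL17a}. By (a), a curve $\alpha$ of the second kind is proportional to the intersection of $L$ with a surface. Hence $K_X\cdot\alpha=0$.

On the generic fiber, $\mathcal S$ thus has degree $\le0$, and it is generically generated by $k(T)^{1/p}$. So it is trivial there, and $r=p^{\dim T}$. Therefore $\varphi^*F_{p*}\O_T\to\mathcal S$ is generically bijective. Now apply \eqref{S} with $\alpha=L\cdot A^{n-2}$.
\end{proof}

\subsection{Two lemmas on groups}
\begin{lem}\label{homog}
Let $\mathbb G$ be a connected algebraic group over $k_0$, and let $P$ be a nef divisor with $\nu(P)=1$ on a model of $\mathbb G$. Suppose that its left translates are numerically proportional to it on common models. Then $n(P)\le2$.
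\end{lem}
\begin{proof}
Translations permute the fibers of the nef reduction, so these are cosets of a subgroup. By Lemma \ref{red}, $P$ descends to a model of a homogeneous space $U$ of dimension $n(P)$. No curve in $U$ has a lift of $P$-degree zero, since we could translate it to a very general one.

Suppose $\dim U\ge3$. Over $k_0$, the group $\mathbb G$ is the product of its linear part and an abelian subvariety (Arima, Rosenlicht; see \cite{Bri17}). One of these has orbits of dimension $\ge2$.

Suppose first that the abelian variety does, and restrict $P$ to a model of a general orbit $O$. A curve contracted to a point of $O$ has degree zero, as we see by translating that point to a general one. By the negativity lemma $P$ descends to $O$. There it is nef and not ample, so it has degree zero on a curve. This is a contradiction.

Otherwise a connected linear subgroup has general orbits of dimension two. Indeed, if the linear part has larger orbits, then a Borel subgroup $B$ has general orbits of dimension $\ge2$, because $B^-B$ is dense; and $B$ has a chain of connected subgroups with steps of dimension one. Divide our subgroup by the reduced stabilizer of a general point, and take a smooth equivariant completion $S$. The finitely many infinitely near points at which $P$ has positive multiplicity are fixed. After blowing them up, $P$ is a nef class on $S$. The Lie algebra generically generates $T_S$, so $-K_S$ is effective. Lemma \ref{surf} now covers $S$ by curves of degree zero, again a contradiction.
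\end{proof}

\begin{lem}\label{comm}
Let $G_i$ be infinitesimal group schemes over $k$, with Lie algebras of bounded dimension and orders tending to infinity. Then they contain commutative subgroup schemes of unbounded order.
\end{lem}
\begin{proof}
For fixed $j$, the $j$-th Frobenius kernels have bounded order, which is at least $p^j$ for large $i$. Their ultraproducts form a formal group of finite positive dimension over an algebraically closed field. By \L o\'s's theorem it suffices to show that a reduced formal subgroup $\mathfrak G$ of minimal positive dimension is commutative. We use Dieudonn\'e's algebraic hull \cite{Die73}.

If $\mathfrak G$ is not commutative, it acts nontrivially by conjugation on the jets of some order. By minimality it then maps with finite kernel onto a formal subgroup $\mathfrak G'$ of some $\mathrm{GL}_m$. Let $G$ be the Zariski closure of $\mathfrak G'$. The normalizer of $\mathfrak G'$ is Zariski closed, so $\mathfrak G'$ is normal in $\widehat G$. The kernel of the conjugation action of $G$ on $\widehat G/\mathfrak G'$ is Zariski closed and contains $\mathfrak G'$, so this quotient is commutative. Thus $\mathfrak G'$ contains the completion of $[G,G]$.

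If $[G,G]\ne1$, it contains $\mathbb G_a$ or $\mathbb G_m$, whose completion equals $\mathfrak G'$ by minimality. So $\mathfrak G'$ is commutative in any case. The commutator then maps the reduced formal scheme $\mathfrak G\times\mathfrak G$ to an infinitesimal group, and is trivial.
\end{proof}

\subsection{A multiplicity estimate}
Let $M$ be a big Weil $\Q$-divisor on a normal projective variety $Z$ of dimension $D$. Multiples $mM$ are always taken integral. Let $M_m$ be the free part of $|mM|$ on a model. For a very general subvariety $V$ put
$$\deg_MV=\sup_m\,(M_m/m)^{\dim V}\cdot V .$$
Thus $\deg_MZ=\vol(M)$. Call a sheaf $\F$ \emph{$\eta$-generated} if $\F^{(q)}(mM)$ is generically generated for some $q$ and some $0\le m\le\eta q$.

Fix a very general point $x$. Let $W^t_m\subset H^0(mM)$ consist of the sections with $\mult_x\ge mt$, and let $\mathbf B(t)$ be the common zero locus of all $W_m^t$. Put
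$$\tau(M)=\sup\{t:\mathbf B(t)\ne Z\},\qquad\sigma(M)=\sup\{t: x\text{ is isolated in }\mathbf B(t)\}.$$
These numbers do not depend on $x$.

If $t<\sigma$, then large divisible multiples $jM$ separate $tj$-jets at $x$. To see this, take $t<t'<\sigma$, sections $s_1,\dots,s_D\in W^{t'}_m$ with an isolated zero at $x$, and $s_0\in H^0(mM)$ with $s_0(x)\neq0$. Multiply the monomials of degree $l$ in the $s_i$ by a fixed space of sections surjecting onto $\O_x/(s_1,\dots,s_D)$. The products surject onto $\O_x/(s_1,\dots,s_D)^{l+1}$. Counting jets now gives $0<\sigma\le\vol(M)^{1/D}\le\tau$.

In the next two statements we assume that $F_{q_0*}\O_Z$ and $\omega_Z^{-1}$ are $\eta$-generated. We call $t>0$ \emph{admissible} if $t\big(\frac1{\sigma q_0}+\eta\big)\le1$.

\begin{lem}\label{diff}
Let $t$ be admissible, and let $V\subset\mathbf B(t/8)$ be a subvariety through $x$. Then every $s\in W^t_m$ has $\mult_Vs\ge mt/(4D(D+1))$.
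\end{lem}
\begin{proof}
Suppose not. Let $q\gg0$ and $q_1=qq_0$. Replace $s$ by a power, so that $m/q_1$ approaches $u=2(D+1)/t$ from below. Choose $j\le2Dq/\sigma$ such that $F_{q*}\O(jM)$ and $F_{q*}\O((j+m)M)$ are generated at very general points. Then
$$\F=F_{q_1*}\O(jM),\qquad\F'=F_{q_1*}\O((j+m)M)$$
are generically quotients of sums of copies of $F_{q_0*}\O_Z$. So they are $\eta$-generated. Both have rank $r=q_1^D$.

Consider multiplication by $s$ as a map $\F\to\F'$. It vanishes at $x$ to order at least $mt/q_1-D\ge D+1$. At a very general point $y\in V$ we have $\mult_ys\le q_1/2D$. Looking at leading monomials, the rank of the map at $y$ is at least $(q_1-q_1/2D)^D\ge r/2$.

Pull back by $F_{q'}$ and twist by $m'M$, with $m'\le\eta q'$, so that both sheaves are generated at $y$. The fiber of the second at $y$ has a basis of global sections, at least half of which are images of sections of the first. Their determinant does not vanish at $y$, and has multiplicity at least $q'r(D+1)/2=q'rut/4$ at $x$. By \eqref{grr} and the hypothesis on $\omega_Z^{-1}$, we may add to its divisor an effective $\Q$-divisor missing $y$ so as to obtain the class
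$$q'r\Big(u+\frac{2D}{\sigma q_0}+2\eta\Big)M .$$
The coefficient is at most $2q'ru$. Hence $y\notin\mathbf B(t/8)$, a contradiction.
\end{proof}

\begin{prop}\label{zero}
Let $t_0>\sigma$, with $8^Dt_0$ admissible. There is $t\in[t_0,8^Dt_0]$ such that either $\tau\le t$, or a component $V$ of $\mathbf B(t)$ of maximal dimension at $x$ satisfies $0<\dim V<D$ and
$$t^{D-\dim V}\deg_MV\le C\min\{t^D,\vol(M)\}.$$
Here $C$ depends only on $D$.
\end{prop}
\begin{proof}
The dimensions at $x$ of $\mathbf B(8^lt_0)$, $0\le l\le D$, are positive and nondecreasing. So for some $t=8^lt_0$ there is a component $V$ of $\mathbf B(t)$, of maximal dimension at $x$, which lies in $\mathbf B(t/8)$. Assume $t<\tau$, and let $c=D-\dim V$.

For divisible $m$, intersect successively $c$ general members of $W^t_m$, viewed in $|M_m|$. At each stage set aside the components in the base locus. By Lemma \ref{diff}, $V$ occurs with multiplicity at least $(mt)^c/C$. The part outside the base locus has $M_m$-degree at least the moving self-intersection number $v_m$ of $W_m^t$. Thus
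$$(mt)^c\,M_m^{D-c}\cdot V\le C(M_m^D-v_m).$$
Fujita approximation on the blow-up at $x$ gives $\lim v_m/m^D\ge\vol(M)-t^D$. The assertion follows.
\end{proof}

\section{Flat sheaves}\label{sec:flat}

Theorem \ref{main} will be reduced to showing that the following situation does not occur.

\begin{setting}\label{set}
Let $T$ be a normal projective variety of dimension $n\ge3$ over $k_0$. Let $P$ be a nef Cartier divisor with $\nu(P)=1$, of positive degree on all very general curves. Let $\varphi:X\dashrightarrow T$ be a dominant generically finite map from a smooth projective variety, which contracts no divisor. Assume that $P$ and $L=\varphi^*P$ have the same pullback to a common model. Fix ample divisors $A$ on $X$ and $A_T$ on $T$, each of which stays very ample after adding any nef Cartier divisor. Put $\deg E=E\cdot L\cdot A^{n-2}$ on $X$, and $\deg E=\deg\varphi^*E$ on $T$. Assume $\deg K_T\le0$.
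\end{setting}

We work in this setting, over $k$. An effective divisor of degree zero is \emph{negligible}. On a negligible divisor of $X$, the class $L$ is numerically trivial.

\begin{defn}
A reflexive sheaf $\G$ on $X$ is \emph{positive} if for every $\delta>0$ some sheaf
$$\G^{(q)}(aA+bL+B),\qquad 0\le a\le\delta q,\quad b\ge0,\quad B\text{ negligible},$$
is generically generated. It is \emph{small} if for every $\varepsilon>0$ there is a negligible $B$ such that
$$\G^{(q)}\big(\lfloor\varepsilon q/\theta\rfloor(A+\theta^nL)+qB\big)$$
is generically generated for all large integers $\theta$ and all $q\ge q(\theta)$. We use the same terms on $T$, with $A_T$ and $P$.
\end{defn}

Small sheaves are positive. The classes $(A+\theta^nL)/\theta$ have bounded volume, so smallness says that a twist of arbitrarily small volume suffices. The next proposition is where $n\ge3$ is essential.

\begin{prop}\label{smallX}
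Let $\G$ be reflexive of degree zero on $X$. If $\G^\vee$ is positive, then $\G$ is small.
\end{prop}
\begin{proof}
Put $r=\rk\G$.

\underline{Step 1:} \emph{There is $c$ such that, for arbitrarily large $q$ and suitable $b$, the sheaf $\G^{\vee(q)}(cA+bL)$ is generated at the generic point of every non-negligible prime divisor.}

For negligible $B$ we have $h^0\big(mB,m(\delta A+bL)\big)=O(m^n)$, uniformly in $b$. So $\delta A+bL-B$ is big for $b\gg0$, and we may omit $B$ from the definition of positivity. Thus $\G^{\vee(q_1)}(M)$ is generically generated for some $M=aA+bL$ with $1\le a\le\delta q_1$.

Let $q'$ be the least power of $p$ above $ra\deg A$. The number $q=q_1/q'$ is large when $\delta$ is small. A determinant of $r$ independent sections has degree $ra\deg A$. So it vanishes to order less than $q'$ along each non-negligible prime divisor $E$.

View the sections as sections of $\G^{\vee(q)}\otimes F_{q'*}\O(M)$. A power of a uniformizer of $E$, with exponent below $q'$, is sent to $1$ by a local functional on $F_{q'*}\O(M)$. Hence the images of our sections under local functionals generate $\G^{\vee(q)}$ at $E$. Finally,
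$$\mathcal Hom\big(F_{q'*}\O(M),\O(cA+bL)\big)=F_{q'*}\O\big((1-q')K_X+(cq'-a)A+(q'-1)bL\big).$$
By Fujita vanishing this sheaf is $0$-regular, hence globally generated, for some $c$ depending only on $(X,A)$.

\underline{Step 2:} \emph{We have $\ch_2(\G)\cdot L\cdot A^{n-3}\ge0$.}

Let $\F$ be the reflexive hull of the subsheaf generated by global sections in Step 1. On a general surface of class $(A+NL)A^{n-3}$ it is generated off a finite set, hence nef. So $c_2\le c_1^2$ there. Letting $N\to\infty$ and using the Hodge index theorem, we get
$$\ch_2(\F)LA^{n-3}\ge-\tfrac12c_1(\F)^2LA^{n-3}\ge-\tfrac12r^2c^2\deg A .$$
The sheaf $\F$ differs from $\G^{\vee(q)}(cA+bL)$ only along negligible divisors. So the left side is $q^2\ch_2(\G)LA^{n-3}+O(1)$. Now let $q\to\infty$.

\underline{Step 3:} Put $N=\theta^n$, $H=A+NL$ and $h=H^n\asymp N$. Take a very general flag $X=X_n\supset\dots\supset X_1$ of $H$-sections. In this step $C$ is independent of $N$, and $q$ is large in terms of $N$.

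By positivity of $\G^\vee$, subsheaves of $\G^{(q)}$ have degree $\le0$. Since $L^2\equiv0$, all Harder--Narasimhan slopes of $\G^{(q)}$ with respect to $H$ lie in $[-Cq,Cq]$. By Step 2 and the Hodge index theorem, $-\ch_2(\G)H^{n-2}$ and $c_1(\G)^2H^{n-2}$ are at most $C$. Apply Theorem \ref{langer} along the flag to all the $\G^{(q)}$. We find that the slopes $q\mu_i$ of $\G^{(q)}|_{X_1}$ satisfy
\begin{equation}\label{slopes}
\mu_i^2\le Ch .
\end{equation}

Restrict an exact sequence $0\to\G\to\O(a_0A)^{\oplus l_0}\to\O(a_1A)^{\oplus l_1}$ to $X_2$. It shows that $H^1(X_2,\G^{(q)}(mH))=0$ for $m\le-Cq$. For $|m|\le Cq$, formula \eqref{h0} and Serre duality bound $h^0+h^2$ on $X_2$ by $\sum(q\mu_i+mh)^2/2h+o(q^2)$. Riemann--Roch then gives
$$h^1\big(X_2,\G^{(q)}(mH)\big)\le q^2\Big(\sum\frac{\mu_i^2}{2h}-\ch_2(\G)H^{n-2}\Big)+o(q^2)\le Cq^2 .$$
The same bounds give $h^2\le Cq^2$ for $m\ge0$. Summing the restriction sequences from $m=-Cq$ upwards, we obtain by induction on $j\ge2$ that
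\begin{equation}\label{count}
(h^0-h^1)\big(X_j,\G^{(q)}(mH)\big)\ge rh\,m_+^j/j!-Cq^j\qquad(m\le q).
\end{equation}
For $j=n$ the error is too large. We use \eqref{count} only for $j=n-1$.

\underline{Step 4:} Given $\varepsilon$, fix $\delta\ll\varepsilon^n$. Take $q_1$ and $M=cA+bL$ as in Step 1, with $(r+1)c<\delta q_1$. Dualizing gives $\G^{(q_1)}\subset\O(M)^{\oplus l}$. The saturation $\G'$ is contained in $\G^{(q_1)}(B)$ for some negligible $B$. Wedging with $\det\G'$ embeds $\O(M)^{\oplus l}/\G'$ in a sum of line bundles of degree $(r+1)c\deg A$.

Let $N\ge b$, $q\gg0$, $j=\lceil\delta q\rceil$ and $\G''=\G'^{(q/q_1)}$. After pulling back by $F_{q/q_1}$ and twisting by $-jH$, the quotient has no sections, for reasons of degree. The middle term has no $H^1$, by Fujita vanishing and duality. Hence $H^1(X,\G''(-jH))=0$.

Put $m=\lfloor\varepsilon q/\theta\rfloor$, with $\theta$ so large that $m\le j$. Every section of $\G^{(q)}(mH)$ on the thickening $(m+j)X_{n-1}$ lifts to a section of $\G''(mH)$ on $X$. The thickening has at most $2j$ layers, so \eqref{count} gives
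$$h^0(X,\G''(mH))\ge rh\,m^n/n!-C\delta q^n .$$
Here $hm^n\asymp\varepsilon^nq^n$. So the right side exceeds $(r-\frac12)hm^n/n!$.

On the other hand $\G''\subset\G^{(q)}(qB)$, and $B\cdot H^{n-1}$ does not depend on $N$. By \eqref{h0} and \eqref{slopes}, a subsheaf of $\G''(mH)$ of rank less than $r$ has at most
$$(r-1)h\big(m+Cq/\sqrt h\big)^n/n!+o(q^n)$$
sections. As $n\ge3$, we have $1/\sqrt h=o(1/\theta)$. So for large $\theta$ the sections generate $\G''(mH)$ generically.
\end{proof}

\begin{prop}\label{smallT}
Proposition \ref{smallX} also holds on $T$.
\end{prop}
\begin{proof}
Let $\G$ be as in that proposition, but on $T$. The reflexive pullback $\varphi^*\G$ is small. Take $A$ effective, and let $s$ be a section of $\varphi^*\G^{(q)}(aA+bL+qB)$. Let $w$ be a valuation of $k(X)$ extending the order along a prime divisor $E\subset T$. We claim that $s$, as a rational section of $\G^{(q)}(bP)$, has a pole of order at most $a\,w(A)+c_wq$. Here $c_w$ depends only on $w$, $\G$ and $B$, and it vanishes unless $E$ is one of finitely many negligible divisors.

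This is clear if $w$ is centered at a divisor of $X$. There are finitely many other $w$. For each, an embedding of $\varphi^*\G(B)$ in a sum of line bundles gives some $c_w$. It remains to show that $c_w=0$ works when $E$ is not negligible. In this case $P|_E\not\equiv0$, so the center of $w$ lies in no negligible divisor of $X$.

Take a generic basis of sections of $\G^{\vee(q')}(a'A_T+b'P+B')$, with $a'\le\delta q'$ and $q'\ge q$. Its determinant has order $O(\delta q')$ along $E$. Pairing the basis with $s^{q'/q}$ gives sections of a line bundle on the smooth variety $X$. Cramer's rule now bounds the pole of $s$ by $a\,w(A)+O(\delta q)$. Letting $\delta\to0$ proves the claim.

Take coordinates of the sections $s$ in a fixed basis of $k(X)/k(T)$. We obtain sections of $\G^{(q)}(aA_1+bP+qB_1+D_0)$ which generate it generically. The divisors $A_1$ and $D_0$ are fixed, and $B_1$ is negligible and depends only on $\G$ and $B$. So $\G$ is small.
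\end{proof}

\begin{defn}
A reflexive sheaf on $T$ is \emph{flat} if it is positive and has degree zero.
\end{defn}

Applying Proposition \ref{smallT} twice shows that a flat sheaf and its dual are small. Tensor products of flat sheaves are flat. So are reflexive subsheaves and quotients of degree zero.

\begin{prop}\label{push}
The sheaf $\omega_T$ is flat. If $\G$ is flat, then so is $F_{p*}\G$.
\end{prop}
\begin{proof}
First, the Seshadri constant of $A_T+bP$ at a very general point $x$ tends to infinity with $b$. Indeed, fix $t$ and a subvariety $V\ni x$ of positive dimension. Since $P|_V\not\equiv0$, for large $b$ there is a nonzero section of some $m(A_T+bP)|_V$ vanishing to order $mt$ at $x$. Curves $C\subset V$ outside its zero locus satisfy $(A_T+bP)\cdot C\ge t\mult_xC$. The other curves are handled by induction on $\dim V$.

Hence, for every $\delta>0$, there is $b$ such that $F_{q*}\O(\lceil\delta q\rceil(A_T+bP))$ is generically generated for $q\gg0$. Taking determinants, \eqref{grr} shows that $\omega_T$ is positive. So its degree is nonnegative. It is therefore zero, and $\omega_T$ is flat.

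Let $\F=F_{p*}\G$ have rank $\rho$. By \eqref{grr}, $\det\F$ is flat, so we only need positivity. By the above and the positivity of $\G$, there is $M=aA_T+bP+B$ with $a\le\delta q$ such that
$$\E=F_{q*}\O(M)\quad\text{and}\quad\F'=F_{p*}(\G\otimes\E)=F_{pq*}\big(\G^{(q)}(M)\big)$$
are generically generated. Put $r=q^n$, and choose an injection $\O^{\oplus r}\to\E$, with determinant divisor $E$. The induced injection $\F^{\oplus r}\to\F'$ has determinant divisor $E'=p^{n-1}\rk\G\cdot E$. We get generically surjective maps
$$\textstyle\bigwedge^r\F'\to\big(\bigwedge^r\F^{\oplus r}\big)(E')\to\F^{\otimes r}(E').$$
So $\F^{\otimes r}(E')$ is generically generated. The class $E'/r$ is a fixed multiple of $M/q+(1-1/q)K_T/2$.

For $m=\rho(q'-1)+q'$, the Cartier operator on the fibers gives a surjection $\mathrm{Sym}^m\F\to\F^{(q')}\otimes(\det\F)^{q'-1}$. Hence
$$\F^{(q')}\otimes(\det\F)^{q'-1}\big(\lceil m/r\rceil E'\big)$$
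is generically generated after a twist independent of $q'$. The sheaves $\omega_T^{-1}$ and $(\det\F)^{-1}$ are positive, and $\delta$ is arbitrary. So $\F$ is positive.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

If $n(L)=\dim X$, put $T=X$ and $P=L$. Otherwise we may assume that $X$ is not uniruled, and we take $T$ and $P$ from Lemma \ref{red}. In both cases $\varphi^*K_T\cdot L\cdot A^{\dim X-2}\le0$, by hypothesis or by Lemma \ref{KT}. If $\dim T=1$, then $L$ is semi-ample, because numerically trivial divisors are torsion. So it suffices to exclude $\dim T\ge2$.

We may assume that $A$ is twice a very ample divisor. Cut $X$ by general members of $|A|$ until it is generically finite over $T$. Outside codimension two, $\varphi$ is an equidimensional morphism. Each cut preserves this, since containing a curve imposes at least three conditions on $|A|$. If $\dim T=2$, we get $K_T\cdot P\le0$. Lemma \ref{surf}, applied on a resolution, then contradicts Lemma \ref{red}(b).

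We are therefore in Setting \ref{set}, and from now on $n=\dim T\ge3$.

\medskip
\underline{Step 1:} \emph{Monodromy.}

Consider the category of flat sheaves on $T$, with morphisms defined outside negligible divisors. The image of a morphism has degree zero, so it is saturated outside negligible divisors. Hence this is a rigid abelian tensor category. A nonconstant function with negligible poles would cover $T$ by curves of $P$-degree zero, so $\mathrm{End}(\O_T)=k$.

By Tannakian duality \cite{Del90}, a flat sheaf has an affine monodromy group scheme $G$ of finite type, and a $G$-torsor $Q\to T^\circ$. Here $T^\circ$ is smooth, and its complement is the union of a negligible divisor and a set of codimension $\ge2$. Indeed, the stalk at each non-negligible prime divisor is a fiber functor, so the generic torsor extends there. Associated bundles are flat, and their saturated subsheaves of degree zero correspond to $G$-submodules. In particular $H^0(Q,\O_Q)=k$.

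Apply this to the sheaves $F_{q*}\O_T$. There are two cases.

If one of their groups has positive dimension, divide it by a Frobenius kernel to make it smooth, and fix this quotient $G$. Then $Q$ is a smooth variety. The group $G$ contains $\mathbb G_a$ or $\mathbb G_m$, and so has arbitrarily large finite commutative subgroups.

Otherwise all these groups are finite. The Fitting ideals of the $\O_Q$-module $F_{p*}\O_Q$ are flat by Proposition \ref{push}. They correspond to $G$-stable ideals of $\O(G)$, and so are trivial. By Kunz's theorem $Q$ is a smooth variety, after shrinking $T^\circ$ as allowed above. Hence $\dim\mathrm{Lie}\,G\le n$. The algebra $F_{q*}\O_T$ becomes constant on $Q$, so $k(T)^{1/q}\subset k(Q)$ and $|G^0|\ge q^n$. By Lemma \ref{comm}, we again find arbitrarily large commutative subgroup schemes as $q$ varies.

Put $g=\dim G$ and $d=n+g$. Fix a finite commutative $\Sigma\subset G$ whose order is large in terms of $d$. Define smooth varieties
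$$Y^\circ=Q/\Sigma,\qquad Z^\circ=(Q\times Q)/\Sigma,$$
using the diagonal action. The map $\pi:Z^\circ\to Y^\circ\times Y^\circ$ makes $Z^\circ$ a groupoid over $Y^\circ$. Because $\Sigma$ is commutative, $\pi$ is a $\Sigma$-torsor which is trivial over the diagonal.

The sheaves
\begin{equation}\label{list}
F_{q*}\O_{Y^\circ},\quad\omega^{-1}_{Y^\circ},\quad F_{q*}\O_{Z^\circ},\quad\omega_{Z^\circ}^{-1},\quad\pi_*\O_{Z^\circ}\simeq(\pi_*\O_{Z^\circ})^\vee
\end{equation}
are quotients of pullbacks of flat sheaves, or of external products of flat sheaves. To see this, note that all our torsors have trivial relative dualizing sheaf. So the trace maps exhibit each sheaf in \eqref{list} as a quotient of the direct image of $F_{q*}\O$, $\omega^{-1}$ or $\O$ from $Q$ or $Q\times Q$. By Proposition \ref{push}, the direct images on $T^\circ$ of $F_{q*}\O_Q$ and $\omega_Q^{-1}$ are unions of flat sheaves. The assertion follows because $Q\to T^\circ$ is affine.

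\medskip
\underline{Step 2:} \emph{Polarizations.}

If $g>0$, choose a finite dimensional $G$-submodule of $\O(G/\Sigma)$ which contains $1$ and generates the algebra. Extend its associated bundle to a coherent sheaf $\O_T\subset\A_1\subset k(Y^\circ)$, and let $\A_j$ be the $j$-th power of $\A_1$ in $k(Y^\circ)$. Let $f:Y\to T$ be the normalization of $\mathrm{Proj}\bigoplus\A_j$, and let $\xi$ be the divisor at infinity. If $g=0$, let $Y$ be the normalization of $T$ in $k(Y^\circ)$, and put $\xi=0$.

Let $\pi:Z\to Y\times Y$ be the normalization in $k(Z^\circ)$. A subvariety of $Y\times Y$ or of $Z$ is a \emph{correspondence} if it is dominant and generically finite over both factors. Subscripts $1,2$ denote pullbacks from the factors.

\begin{lem}\label{pol}
There is a sequence of big $\Q$-divisors $M$ on $Y$ along which the following hold.
\begin{itemize}
\item[(a)] $\vol(M)\to1$.
\item[(b)] Fix countably many coherent extensions of $\O_{Y^\circ}$ and of the sheaves \eqref{list}. Each is $\eta$-generated with $\eta\to0$, with respect to $M$, $M_1+M_2$ or $M_Z=\pi^*(M_1+M_2)$.
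\item[(c)] The infimum of $\deg_MV$, over very general $V\subset Y$ with $0<\dim V<d$, tends to infinity.
\item[(d)] For every $C$, eventually $P_1$ and $P_2$ are numerically proportional on each very general correspondence in $Y\times Y$ of degree at most $C$.
\end{itemize}
\end{lem}
\begin{proof}
Put $H=(A_T+\theta^nP)/\theta$ and $M'=f^*H+R\xi+B$. Here $B\ge0$ lies over negligible divisors and sets of codimension $\ge2$ in $T$. We choose, in this order, $R$ large, $\varepsilon\le1/2R$ small, $B$ large and $\theta$ large. Let $\Gamma\subset X$ be a very general curve of class $(A+\theta^nL)^{n-1}$. It misses the preimage of any given set of codimension two in $T$. The degree of $H$ on $\Gamma$ is $O(\theta^{n-1})$, and the degree on $\Gamma$ of a class of degree zero does not depend on $\theta$.

Suppose $g>0$. Since $\A_1$ is small, some $\A_1^{(q)}(q(\varepsilon'H+B_\varepsilon))$ has a generic basis of global sections, where $\varepsilon'\le\varepsilon$ and $B_\varepsilon$ is negligible. Let $q\zeta$ be the free part of the resulting linear system on $Y$. Then $\zeta$ is nef on a model, and equals $\xi$ on very general fibers. If $g=0$, put $\zeta=0$. For large $B$ we have
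\begin{equation}\label{lower}
\deg_{M'}V\ge\big(\tfrac12f^*H+R\zeta\big)^{\dim V}\cdot V .
\end{equation}

\emph{The volume.} We show that $v=\vol(M')\asymp R^g$, with constants independent of $R$. The lower bound is \eqref{lower}. For the upper bound, by \eqref{h0} on $X$, it suffices to show that $f_*\O(mM')$ has slopes at most $O(m\theta^{n-1})$ on $\Gamma$. This is clear if $g=0$.

If $g>0$, let $Y_\Gamma=\mathrm{Proj}\bigoplus\A_j|_\Gamma$, with fiber class $\Phi$. Its generic fiber is geometrically reduced. The class $\xi'=\xi+\lambda\Phi$ is nef for some $0\le\lambda=O(\varepsilon\theta^{n-1})$. All $\A_j$ have degree zero, so $\xi^{g+1}\cdot Y_\Gamma$ does not depend on $\theta$. Hence $\xi'^{\,g+1}\cdot Y_\Gamma=O(\varepsilon\theta^{n-1})$. A slope larger than $\mu$ makes $mM'-\mu\Phi$ pseudo-effective on a component of $Y_\Gamma$. Intersecting with $\xi'^{\,g}$ gives $\mu\le O(m\theta^{n-1})$, as $R\varepsilon\le1$.

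Take $M$ to be a rational approximation of $v^{-1/d}M'$. Then (a) holds. Pullbacks of flat sheaves are generically generated after a Frobenius pullback and a twist by $q(\varepsilon f^*H+B')$, with $B'$ of the same kind as $B$. The maps from them to a fixed extension have poles bounded by a fixed multiple of $\xi$ plus a divisor of this kind. Since $v^{1/d}/R\to0$, and $\varepsilon$ and $B$ are chosen after $R$, we obtain (b).

\emph{Subvarieties.} Let $V$ be as in (c). Put $w=\dim f(V)$ and $u=\dim V-w$. If $w=0$, then $\deg_MV$ is at least a constant times $(R/v^{1/d})^u$, which tends to infinity. If $0<w<n$, then $P\cdot A_T^{w-1}\cdot f(V)\ge1$, and \eqref{lower} gives $\deg_{M'}V\ge2^{-n}\theta$.

Let $w=n$, so that $u<g$. Suppose that $\deg_{M'}V$ stays bounded as $\theta\to\infty$. By \eqref{lower}, the degree $e$ of the generic fiber of $V\to T$ is bounded, and so is $\zeta^{u+1}(f^*H)^{n-1}\cdot V$. The Chow form of this fiber spans a saturated rank one subsheaf $\mathcal L$ of the flat sheaf $(\mathrm{Sym}^e\A_1^\vee)^{\otimes(u+1)}$. If $\deg\mathcal L=0$, then the geometric generic fiber of $V$ is $G$-stable. This is impossible, since it meets $G/\Sigma$ in a proper subset. So $\deg\mathcal L\le-1$.

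Let $V_\Gamma\subset Y_\Gamma$ be the horizontal cycle induced by $V$. The height of a cycle is the height of its Chow form, so
$$\xi^{u+1}\cdot V_\Gamma=-\deg(\mathcal L|_\Gamma)\ge\theta^n-O(1).$$
On the other hand, $\xi'-\zeta$ is effective and vertical on $Y_\Gamma$. The determinant of the generic basis bounds it by $O(\theta^{n-1})$ fibers. Moreover a fixed multiple of $A_T$ dominates $A$ on a common model of $X$ and $T$. Hence
$$\xi^{u+1}\cdot V_\Gamma\le\zeta^{u+1}\cdot V_\Gamma+O(\theta^{n-1})=O(\theta^{n-1}),$$
a contradiction. This proves (c).

\emph{Correspondences.} Let $V$ be as in (d), with image $W\subset T\times T$. If $\dim W>n$, then a very general fiber of $V$ over the first copy of $T$ has a very general image of positive dimension in the second. So $H_1^n\zeta_1^{g-1}H_2\cdot V\ge\theta^{n-1}$, which is too large. Hence $\dim W=n$. Now
$$(H_1+H_2)^n\zeta_1^g\cdot V\ge\theta^n\,P_1P_2(A_{T,1}+A_{T,2})^{n-2}\cdot W .$$
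So the last intersection number, an integer, vanishes for large $\theta$. The Hodge index theorem gives (d). A diagonal choice of $R,\varepsilon,B,\theta$ gives the required sequence.
\end{proof}

From now on $M$ is far out in the sequence, and $c,C,C_0,C_1$ are positive constants depending only on $d$. In particular, they do not depend on $\Sigma$.

\medskip
\underline{Step 3:} \emph{Multiplicities on $Y$.}

Apply Proposition \ref{zero} on $Y$, with $t_0=2\sigma(M)$ and $q_0$ large. By Lemma \ref{pol}(c), its second alternative does not occur. So $\tau(M)\le C\sigma(M)$, and
\begin{equation}\label{iso}
c\le\sigma(M)\le\tau(M)\le C .
\end{equation}

Sections of multiples of $M_Z$ are integral over the section ring of $M_1+M_2$. So degrees on $Z$ can be computed by pulling back free parts from the two factors. In particular $\vol(M_Z)\le C|\Sigma|$.

The degree of a very general subvariety of $Y\times Y$ is at least the degree of its projection to a factor times the degree of a very general fiber. So Lemma \ref{pol}(c) also gives:
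\begin{itemize}
\item[$(*)$] A very general $V\subset Z$ with $0<\dim V<2d$, whose degree is bounded along the sequence, has dimension $d$. It is a correspondence or the closure of a fiber of $Z^\circ\to Y^\circ$.
\end{itemize}
Such a fiber is isomorphic to $Q$, and has degree $|\Sigma|\vol(M)$.

\medskip
\underline{Step 4:} \emph{We have $\tau(M_Z)\ge c|\Sigma|^{1/d}$.}

Say that a sheaf is \emph{bounded by $\lambda$} if some pullback by $F_{q'}$ has a filtration whose factors embed in sums of copies of $\O(mM)$, with $m\le\lambda q'$. A nonzero section of such a sheaf has multiplicity at most $\lambda\tau(M)$ at a very general point: look at its first nonzero graded component. Bounds add under tensor products. We use the same notion on $Y\times Y$ and $Z$.

Fix a small $\delta>0$, and go so far in the sequence that $\eta\ll\delta$. For $q\gg0$ take $j\in[\delta q/2,\delta q]$. Put $\E=F_{q*}\O_Y(jM)$ and $r=q^d$. The sheaf $\E^{(q)}$ is filtered with factors $(I^l/I^{l+1})(jM)$, where $I$ is the ideal of the diagonal in its $q$-Frobenius neighbourhood. Multiplication pairs the pieces of degrees $l$ and $l'=d(q-1)-l$ perfectly into $\omega_Y^{q-1}$. So $I^l/I^{l+1}$ embeds in $(\mathrm{Sym}^{l'}\Omega_Y)^\vee\otimes\omega_Y^{q-1}$. The sheaf $\Omega_Y$ is $\eta$-generated, being a quotient of $F_p^*F_{p*}\O_Y$. Hence $\E$ is bounded by $2\delta$.

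Put $\mathcal V=\pi^*(\E\boxtimes\E)$. Its sections are those of $(\pi_*\O_Z)^{(q)}(jM_1+jM_2)$. Since $\pi_*\O_Z$ is $\eta$-generated of rank $|\Sigma|$,
$$\rho:=h^0(Z,\mathcal V)\ge c|\Sigma|\delta^{2d}r^2 .$$
The trivialization of $\pi$ over the diagonal has poles bounded by a fixed divisor $E_0$ outside $Y^\circ$. So restriction to the diagonal maps $H^0(\mathcal V)$ to $H^0(Y,\E\otimes\E(E_0))\otimes_k\O(\Sigma)$. Sections of $\E\otimes\E(E_0)$ are sections of $\E^{(q)}(jM+qE_0)$, which has rank $r$ and is bounded by $4\delta q$. Counting jets and using \eqref{iso}, we get
$$\rho_0:=h^0(Y,\E\otimes\E(E_0))\le C\delta^dr^2 .$$
Choose $\delta=C|\Sigma|^{-1/d}$, with the constant so large that $\rho\ge2\rho_0$.

Suppose $2\delta\tau(M_Z)<1$. Then no nonzero section of $\mathcal V$ vanishes at a very general point. So the wedge product of a basis of $H^0(\mathcal V)$ is a nonzero section $s$ of $\bigwedge^\rho(\E\boxtimes\E)\otimes\pi_*\O_Z$ on $Y\times Y$.

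Localize at the generic point of the diagonal. Modulo the ideal of the diagonal, the $\rho$ sections lie in a $\pi_*\O_Z$-submodule with $\rho_0$ generators. Therefore $s$ vanishes along the diagonal to order at least $\rho-\rho_0\ge\rho/2$.

Restrict $s$ to $Y\times\{y\}$, with $y$ very general. We get a nonzero section of a sheaf bounded by $3\delta\rho$, with multiplicity at least $\rho/2$ at $y$. So $1\le6\delta\tau(M)$. As $|\Sigma|$ is large, this contradicts \eqref{iso}. Hence $\tau(M_Z)\ge1/2\delta$.

\medskip
\underline{Step 5:} \emph{Correspondences of bounded degree.}

Apply Proposition \ref{zero} on $Z$, with $t_0=2\sigma(M_Z)$. Either $\tau(M_Z)\le C\sigma(M_Z)$, or $(*)$ gives a subvariety $V$ with $\frac12\le\deg V\le C\sigma(M_Z)^d$. In both cases
$$c\le\sigma(M_Z)\le\vol(M_Z)^{1/2d}\le C|\Sigma|^{1/2d}.$$

By Step 4 we can choose $t_0=c|\Sigma|^{1/d}$ with $\sigma(M_Z)<t_0$ and $8^{2d}t_0<\tau(M_Z)$. The number $8^{2d}t_0$ is admissible if $q_0$ is large in terms of $\Sigma$ and $M$ is far enough in the sequence. Apply Proposition \ref{zero} again. By $(*)$ we obtain $t\ge t_0$ such that $\mathbf B(t)$ has dimension $d$ at the chosen point, and a component $V$ with
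$$\deg V\le C\vol(M_Z)/t^d\le C_0 .$$
As $|\Sigma|$ is large, $V$ is not a fiber. So it is a correspondence.

\emph{Claim.} Let $C_1$ depend only on $d$, and let $V'\subset Z$ be a very general correspondence of degree $\le C_1$. Let $z'$ be a generic point of $V'$ over its field of definition. Then the Chow point of $V'$ is algebraic over $k_1(z')$, and has transcendence degree $d$ over $k_1$.

Form $W^t_m$ and $\mathbf B(t)$ at $z'$. Suppose that $s\in W_m^t$ does not vanish on $V'$. By \eqref{iso}, for divisible $m$ the first factor supplies sections of $mM_Z$ with multiplicity $\ge cm$ at $z'$, whose common zero at $z'$ is isolated on $V'$. Intersecting $s$ with $d-1$ general ones gives $tc^{d-1}\le C_1$. This is false, as $|\Sigma|$ is large. So $V'$ lies in $\mathbf B(t)$, and is one of its components. This proves the first assertion. The second follows because $z'$ has transcendence degree $2d$ over $k_1$, and $d$ over the Chow point.

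\medskip
\underline{Step 6:} \emph{The group.}

Let $a$ be the Chow point of $V$. Let $z_1\in V$ be generic over $k_1(a)$, lying over $(x,y)\in Y\times Y$. Choose $z\in Y$ generic over $k_1(x,y)$. Choose a conjugate $(V',b,z_2)$ of $(V,a,z_1)$ with $z_2$ over $(y,z)$. Let $z_3$, over $(x,z)$, be the composite of $z_1$ and $z_2$ in the groupoid $Z^\circ$. Let $V''$ be its locus over $\overline{k_1(a,b)}$. This is a very general correspondence, the image of a component $U$ of $V\times_YV'$.

Let $N_1,N_2,N_3$ be the three pullbacks to $U$ of the free part of $|mM|$, divided by $m$, for divisible $m$. The degrees of $U$ over $V$ and $V'$ are at most $2C_0$. So $(N_1+N_3)N_2^{d-1}\le4C_0^2$, while $N_2^d\ge\frac12$. The Khovanskii--Teissier inequality gives
$$(N_1+N_3)^d\le\frac{\big((N_1+N_3)N_2^{d-1}\big)^d}{(N_2^d)^{d-1}}\le C_1 .$$
Thus $\deg V''\le C_1$, and the Claim applies to $V$, $V'$ and $V''$.

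Let $\gamma$ be the Chow point of $V''$. The points $x,y,z$ are independent. In each of the triples $axy$, $byz$, $\gamma xz$, any two members are independent and the third is algebraic over them. Also $\gamma$ is algebraic over $a,b$. It follows that $(a,b,\gamma,x,y,z)$ satisfies the hypotheses of Theorem \ref{config}. We obtain $\mathbb G$, $a'$, $x'$ and $y'=a'x'$.

Let $Y',Y''\subset Y\times\mathbb G$ be the loci of $(x,x')$ and $(y,y')$. Both are generically finite over $Y$ and over $\mathbb G$. The variety $Y'\times Y''$ is irreducible. So the components of the geometric generic fiber of $y'x'^{-1}:Y'\times Y''\to\mathbb G$ are conjugate. One of them maps onto the image of $V$ in $Y\times Y$. By Lemma \ref{pol}(d), $P_1$ and $P_2$ are proportional on all of them.

Consequently all conjugates over $k(\mathbb G)$ of the pullback of $P$ to $Y'$ are proportional, and likewise for $Y''$. After flattening, their norms are nef divisors $P'$ and $P''$ on models of $\mathbb G$. The pullback of $P'$ to $Y'$ is proportional to $P$, and a general left translate of $P''$ is proportional to $P'$. Hence all left translates of $P'$ are proportional to $P'$.

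These data are of finite type, and each proportionality is the vanishing of an intersection number. Since $(T,P)$ is defined over $k_0$, we may specialize $\mathbb G$, $Y'$ and $P'$ to $k_0$. Nef dimension is invariant under dominant pullback, so $n(P')=n\ge3$. This contradicts Lemma \ref{homog}, and Theorem \ref{main} is proved. \qed

\begin{proof}[Proof of Corollary \ref{iitaka}]
By Corollary \ref{abund}, $\kappa(X)=\nu(K_X)\ge\kappa(X_\eta)$. So we may assume $g(Y)\ge2$ and $n=\dim X\ge2$. A fibration to a curve is separable, so $k(X)k(Y)^{1/p}$ has degree $p$ over $k(X)$. As in \eqref{S}, the class $pK_X-(p-1)f^*K_Y$ is nonnegative on products of nef classes. Testing against $A^{n-1}$ gives $\nu(K_X)=1$. Testing against $K_X\cdot A^{n-2}$ shows that $K_X$ is numerically trivial on $X_\eta$. Hence $\kappa(X)=1$ and $\kappa(X_\eta)=0$.
\end{proof}

\end{document}
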